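\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\LP}{\mathscr{LP}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Real critical points and real spectra]{Real critical points, real spectra, and Fourier transforms with only real zeros}
\author{Claude}
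\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a PT-symmetric Schr\"odinger operator with a polynomial potential has only real eigenvalues whenever all critical points of the potential lie on the axis of symmetry. This holds in every degree at least three and for every symmetric pair of boundary conditions. Among potentials with distinct critical values, the condition characterizes those whose eigenvalues are real for all coupling constants and all such boundary conditions. The proof shows that the Fourier transform of the square of each eigenfunction has only real zeros. By the same method, the Fourier transform of $e^{G(it)}$ has only real zeros if $G''$ is in the Laguerre--P\'olya class. This strengthens a theorem of de Bruijn and Ilieff and proves a conjecture of Br\"and\'en and Chasse, both of which assume that $G'$ is in this class.
\end{abstract}

\maketitle

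\tableofcontents

\section{Introduction and main results}

In 1926, with the Riemann hypothesis in view, G.~P\'olya asked which kernels have a Fourier transform with only real zeros \cite{P26,P27}. N.~G.~de~Bruijn \cite{D} and L.~Ilieff \cite{I} proved that $e^{G(it)}$ is such a kernel if $G$ is even and $G'$ belongs to the Laguerre--P\'olya class. P.~Br\"and\'en and M.~Chasse \cite[Section 5]{BC} replaced evenness by a sign condition on the Taylor coefficients of $G$, and conjectured that this condition is superfluous. Their starting point was de Bruijn's idea that a linear equation can force zeros which are known to lie in a strip onto the real axis. We take up two related questions: (1) What property of the equation is needed for this? and (2) Can the same mechanism force eigenvalues to be real?

The second question leads to a basic problem about non-self-adjoint operators. The operator $-d^2/dx^2+V(x)$ is called \emph{PT-symmetric} if $V(-x)=\overline{V(x)}$ for real $x$. Its eigenvalues are then real or come in conjugate pairs.

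\begin{problem}\label{prob}
Determine the polynomials $V$ for which a PT-symmetric operator $-d^2/dx^2+V(x)$ has only real eigenvalues.
\end{problem}

D.~Bessis and J.~Zinn-Justin conjectured that $x^2+ix^3$ is such a potential, and C.~M.~Bender and S.~Boettcher \cite{BB} extended the conjecture to $-(ix)^N$, $N\ge2$, with boundary conditions along rays in the complex plane. The latter case was proved by P.~Dorey, C.~Dunning and R.~Tateo \cite{DDT}, using functional relations for spectral determinants. K.~C.~Shin \cite{S1} extended their method to polynomials whose coefficients follow certain sign patterns, which settled the original conjecture. His theorem concerns two boundary sectors separated by a single Stokes sector, and this is the problem on the real line only up to degree three. He later treated monomial potentials with all symmetric boundary conditions \cite{S2}. There are also perturbative criteria \cite{CGS}. Non-real eigenvalues occur already for $ix^3+icx$ when $c$ is large and negative \cite{DT,EG}.

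Here we show that both problems are governed by one condition, that a real polynomial should have only real critical points. To our knowledge, this is the first non-perturbative criterion for Problem~\ref{prob} on the real line which covers an open set of potentials in every degree. For potentials with distinct critical values, it is also necessary if the eigenvalues are to be real for all coupling constants and all symmetric boundary conditions (Theorem~\ref{class}).

To state the results we fix some notation. Let $H$ be the open upper half-plane, $D=d/dz$, and $f^*(z)=\overline{f(\bar z)}$. The \emph{Laguerre--P\'olya class} $\LP$ consists of the locally uniform limits of real polynomials with only real zeros. Equivalently \cite[Chapter VIII]{L}, it consists of the functions
\begin{equation}\label{lp}
Cz^ke^{-cz^2+bz}\prod_j\Bigl(1-\frac z{x_j}\Bigr)e^{z/x_j},
\qquad C,b,x_j\in\RR,\quad c\ge0,\quad \sum_j x_j^{-2}<\infty .
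\end{equation}
In the variable $w=ix$ a PT-symmetric potential becomes a real polynomial. For a real polynomial $P(w)=aw^m+\cdots$, call $\theta$ a \emph{Stokes direction} of $P$ if $ae^{i(m+2)\theta}>0$, and a \emph{descent direction} of $P$ if $ae^{im\theta}<0$. For $0<\theta<\pi$, let $\gamma_\theta$ be the contour which comes in to the origin along $\arg w=-\theta$ and goes out along $\arg w=\theta$. Each Stokes direction $\theta\in(0,\pi)$ gives the eigenvalue problem
\begin{equation}\label{evp}
-y''(w)+P(w)y(w)=\lambda y(w),\qquad y(re^{\pm i\theta})\to0\quad(r\to\infty).
\end{equation}

\begin{theorem}\label{spec}
Let $P$ be a real polynomial of degree $m\ge3$ with only real critical points, and let $\theta\in(0,\pi)$ be a Stokes direction of $P$. Then every eigenvalue $\lambda$ of \eqref{evp} is real. If $y$ is an eigenfunction, then
\begin{equation}\label{fy}
f(z)=\int_{\gamma_\theta}y(w)^2e^{zw}\,dw
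\end{equation}
has only real zeros, and $f(0)\ne0$.
\end{theorem}

\noindent
By the usual integration by parts, $f(0)\neq0$ excludes Jordan blocks. On the real line the theorem reads as follows.

\begin{corollary}\label{line}
Let $V$ be a PT-symmetric polynomial of degree $m\ge3$, with positive leading coefficient if $m$ is even. If all zeros of $V'$ lie on the imaginary axis, then all eigenvalues of $-d^2/dx^2+V$ in $L^2(\RR)$ are real. For each eigenfunction $\psi$, the function $\int_{-\infty}^\infty\psi(x)^2e^{izx}dx$ has only real zeros.
\end{corollary}

\begin{example}
Corollary~\ref{line} applies to $x^{2k}+igx^{2k+1}$ for all $k\ge1$ and real $g\ne0$. The case $k=1$ is the conjecture of Bessis and Zinn-Justin. It also applies to $x^4+bx^2+icx$ for real $b,c$ with $27c^2\le8b^3$. For the self-adjoint oscillators $V=x^{2k}$, it shows that the position density of every bound state has a Fourier transform with only real zeros.
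\end{example}

For P\'olya's question, the hypothesis of de Bruijn and Ilieff can be moved from the first derivative to the second.

\begin{theorem}\label{fourier}
Let $G$ be a real entire function such that $G''\in\LP$ and $\Re G(it)\to-\infty$ as $t\to\pm\infty$. If the improper integral
\begin{equation}\label{F}
F(z)=\int_{-\infty}^\infty e^{G(it)}e^{izt}\,dt
\end{equation}
converges for some non-real $z$, then $F$ extends to a non-zero function in $\LP$.
\end{theorem}

\noindent
Since $\LP$ is closed under differentiation, Theorem~\ref{fourier} contains \cite[Conjecture 6.1]{BC}, where convergence of the integral is implicit. Theorems~\ref{spec} and~\ref{fourier} have a common converse.

\begin{theorem}\label{class}
Let $P$ be a real polynomial of degree $m\ge3$, and let $G$ be a real polynomial with $G'=P$. Consider the following statements.
\begin{enumerate}
\item[(i)] All critical points of $P$ are real.
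\item[(ii)] For every real $\beta\neq0$ and every Stokes direction $\theta\in(0,\pi)$ of $\beta P$, the problem \eqref{evp} with potential $\beta P$ has only real eigenvalues.
\item[(iii)] For every real $\beta\neq0$ and every descent direction $\theta\in(0,\pi)$ of $\beta G$, the function $\int_{\gamma_\theta}e^{\beta G(w)+zw}dw$ has only real zeros.
\item[(iv)] All critical values of $P$ are real.
\end{enumerate}
Then \textup{(i)} implies \textup{(ii)} and \textup{(iii)}, and each of these implies \textup{(iv)}. If $P$ takes distinct values at distinct critical points, then all four statements are equivalent.
\end{theorem}

An even measure whose Fourier transform has only real zeros can serve as the single-spin distribution in the Lee--Yang theorem \cite{N}. Even quartic potentials always give such measures, while sextic ones need not \cite{SG}. Theorem~\ref{fourier} gives the exact threshold in two standard families.

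\begin{corollary}\label{sharp}
Let $V(t)=t^6+at^4+bt^2$ with $a\ge0$ and $b\in\RR$. The Fourier transform of $e^{-\beta V}$ has only real zeros for every $\beta>0$ if and only if $5b\le3a^2$. For $V(t)=\cosh t+ct^2/2$ with $c\in\RR$, the same holds if and only if $c\le1$.
\end{corollary}

\noindent
For the sextic, the theorem of de Bruijn and Ilieff reaches only $3b\le a^2$.

We answer question (1) in Section~\ref{sec-zero} with a condition on the \emph{derivative} of the symbol of a differential equation (Proposition~\ref{top}). The function \eqref{fy} satisfies an equation in which $\lambda$ occurs only in the term of order zero, so this condition does not involve $\lambda$. That is why the argument applies before $\lambda$ is known to be real. Section~\ref{sec-saddle} supplies the required information about large zeros. Theorems~\ref{spec} and~\ref{fourier} are proved in Sections~\ref{sec-spec} and~\ref{sec-fourier}, and the converse statements in Section~\ref{sec-converse}.

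\section{Zeros of solutions of differential equations}\label{sec-zero}

In this section we evaluate a differential equation at a highest zero of a solution. For polynomial solutions this device is classical in Heine--Stieltjes theory; see \cite{P12}, and see \cite{Br,Sh} for equations of higher order. We combine it with a perturbation of the lower zeros, of the kind used in \cite[Lemma 2.5]{BC}.

\begin{definition}
An entire function $f$ is \emph{nearly real} if its order lies strictly between $1$ and $2$, it has only finitely many zeros with $|\Im z|\ge\delta$ for each $\delta>0$, and $\log|f(iy)/f(-iy)|$ is bounded as $y\to\infty$.
\end{definition}

\begin{lemma}\label{had}
A nearly real function $f$ has infinitely many zeros, and
\begin{equation}\label{prod}
f(z)=Cz^ke^{bz}\prod_j\Bigl(1-\frac z{z_j}\Bigr)e^{z\Re(1/z_j)},\qquad C\in\CC,\quad b\in\RR .
\end{equation}
\end{lemma}

\begin{proof}
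The order is not an integer, so there are infinitely many zeros. They lie in a strip and $\sum|z_j|^{-2}<\infty$, whence $\sum|\Im(1/z_j)|<\infty$. Hadamard's theorem now gives \eqref{prod} with $b\in\CC$. For large $y$,
\[
\log\Bigl|\frac{f(iy)}{f(-iy)}\Bigr|=-2y\Im b+\sum_j\log\Bigl|\frac{z_j-iy}{z_j+iy}\Bigr| .
\]
The terms of the sum are uniformly $O\bigl(y/(y^2+|z_j|^2)\bigr)$, so the sum is $o(y)$. Hence $\Im b=0$.
\end{proof}

For $\mu\in\RR$, let $\cC_\mu$ be the set of locally uniform limits of complex polynomials without zeros in $\Im z>\mu$. By Hurwitz's theorem, a member of $\cC_\mu$ which has a zero in this half-plane vanishes identically. If $q$ is a non-constant polynomial in $\cC_\mu$, then $\Im(q'/q)<0$ for $\Im z>\mu$. Therefore $D-r$ maps $\cC_\mu$ into itself when $\Im r\ge0$, and
\begin{equation}\label{HP}
g(D)\,\cC_\mu\subseteq\cC_\mu\quad\text{for every polynomial $g$ without zeros in $\Im w<0$.}
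\end{equation}

\begin{proposition}\label{top}
Let $T=\sum_{k=0}^NQ_k(z)D^k$, where $N\ge2$, $Q_k\in\CC[z]$, and $Q_N$ has no non-real zeros. Suppose that the symbol $\sigma(z,w)=\sum_{k=0}^NQ_k(z)w^k$ satisfies
\begin{equation}\label{symb}
\frac{\partial\sigma}{\partial w}(z,w)\ne0\qquad\text{whenever }\ \Im z\cdot\Im w<0 .
\end{equation}
Then every nearly real solution of $Tf=0$ is a constant multiple of a function in $\LP$.
\end{proposition}

\begin{proof}
By Lemma~\ref{had} it is enough to show that all zeros of $f$ are real. The hypotheses are unchanged when $f$ and $Q_k$ are replaced by $f^*$ and $Q_k^*$, so suppose that $f$ has a zero in $H$. It then has a zero $z_0$ of largest imaginary part $\mu>0$. Put
\[
h(z)=\frac{f(z)}{z-z_0},\qquad g(w)=\frac{\partial\sigma}{\partial w}(z_0,w),\qquad A=g(D)h .
\]
The polynomial $g$ has degree exactly $n=N-1$ and no zeros in $\Im w<0$. Since $f^{(k)}(z_0)=kh^{(k-1)}(z_0)$,
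\[
A(z_0)=(Tf)(z_0)=0 .
\]

Infinitely many zeros of $h$ lie in $\Im z<\mu$. We may therefore write $h=q_0h_0$, where $q_0$ is a polynomial of degree $n$ with all its zeros in $\Im z<\mu$. By \eqref{prod}, $h_0\in\cC_\mu$. Since $z_0$ is an ordinary point of the equation, $f$ vanishes there to order less than $N$, so $h_0$ vanishes there to some order $l$ with $0\le l\le n$. Put
\[
q=(z-z_0)^{n-l},\qquad B=g(D)(qh_0).
\]
The function $qh_0$ has a zero of order exactly $n$ at $z_0$, and thus $B(z_0)\ne0$.

For all small complex $\varepsilon$, the zeros of $q_0+\varepsilon q$ lie in $\Im z<\mu$. Hence $A+\varepsilon B\in\cC_\mu$ by \eqref{HP}. Choose $z_1$ close to $z_0$ with $\Im z_1>\mu$, and take $\varepsilon=-A(z_1)/B(z_1)$, which is small. Then $A+\varepsilon B$ vanishes at $z_1$, and so identically. Evaluation at $z_0$ gives $\varepsilon=0$. Thus $g(D)h\equiv0$, and $h$ has order at most one. This is a contradiction.
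\end{proof}

\section{Laplace integrals with nearly real zeros}\label{sec-saddle}

We next show that the integrals in our theorems are nearly real (Proposition~\ref{near}). The saddle point method was used for this purpose, for Fourier integrals with a polynomial exponent, by de Bruijn \cite{D} and by H.~Ki and Y.-O.~Kim \cite{KK}. We need a version which covers all symmetric contours and also applies to eigenfunctions.

Throughout the section, $\rho>2$ and $\pi/\rho\le\theta\le\pi-\pi/\rho$. For $w=re^{i\varphi}$ with $0\le\varphi\le\pi$, let
\[
U(w)=\begin{cases}-\rho^{-1}r^\rho\cos\rho(\varphi-\theta),&|\varphi-\theta|\le\pi/\rho,\\[2pt]
\rho^{-1}r^\rho\,|\cos\rho(\varphi-\theta)|,&\text{otherwise.}\end{cases}
\]
Given $p=e^{i\tau}$ with $0\le\tau\le\pi$, put
\[
\Phi(w)=-\rho^{-1}(e^{-i\theta}w)^\rho-pw,\qquad M(w)=U(w)-\Re(pw),
\]
and define
\begin{equation}\label{alpha}
\alpha=\theta+\frac{\tau+\theta-\pi}{\rho-1},\qquad w_0=e^{i\alpha},\qquad \eta=\tau+\alpha=\pi+\rho(\alpha-\theta).
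\end{equation}
Then $\Phi'(w_0)=0$ and $\Phi''(w_0)=(\rho-1)p/w_0$. The bounds on $\theta$ give $|\alpha-\theta|\le\pi/\rho$, so $0\le\alpha\le\pi$ and $0\le\eta\le2\pi$. Also, $\alpha=0$ if and only if $\eta=0$. For $w=re^{i(\alpha+s)}\in\overline H$,
\begin{equation}\label{rephi}
\Re\Phi(w)=\rho^{-1}r^\rho\cos(\eta+\rho s)-r\cos(\eta+s),
\end{equation}
and this equals $M(w)$ when $-\pi/2\le\eta+\rho s\le5\pi/2$.

\begin{lemma}\label{path}
There is a piecewise smooth path $\Gamma$ in $\overline H$, from a real point to $\infty$, with the following properties.
\begin{enumerate}
\item[(i)] $\Gamma$ ends along a ray on which $|\arg w-\theta|<\pi/(2\rho)$.
\item[(ii)] $\Gamma$ contains $w_0$, and $M<M(w_0)$ at all its other points.
\item[(iii)] $\Gamma$ is smooth at $w_0$, with a tangent vector $\nu$ such that $\Re\bigl(\nu^2\Phi''(w_0)\bigr)<0$. If $w_0$ is real, then $\Gamma$ begins with a vertical segment at $w_0$.
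\end{enumerate}
\end{lemma}

\begin{proof}
The reflection $w\mapsto-\bar w$ replaces $\theta,\tau,\eta$ by $\pi-\theta,\pi-\tau,2\pi-\eta$. We may therefore assume $\eta\le\pi$. The ray with parameter $s$ satisfies (i) exactly when $\pi/2<\eta+\rho s<3\pi/2$.

\smallskip
\emph{Case 1: $\pi/2<\eta\le\pi$.} Take the ray $s=0$, on which $M=(r^\rho/\rho-r)\cos\eta$.

\smallskip
\emph{Case 2: $\eta=\pi/2$.} Here $M(w_0)=0$, and $M=r\sin s-\rho^{-1}r^\rho\sin\rho s$ for small $s$. Take the curve $s=\varepsilon\min(r-1,1)$ with $\varepsilon>0$ small. For $0<r<1$ we have $M\le(r^\rho-r)\sin|s|<0$. For $r>1$ we have $M\le rs\bigl(1-r(1-\rho^2s^2/6)\bigr)<0$. The tangent $\nu=w_0(1+i\varepsilon)$ gives $\Re(\nu^2\Phi''(w_0))=-2\varepsilon(\rho-1)$. Cut the curve at a small radius $r_1$, and join it to the positive axis along $|w|=r_1$. On this arc $0\le\arg(pw)\le(\pi-\varepsilon)/2$, so $M\le r_1^\rho-r_1\sin(\varepsilon/2)<0$.

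\smallskip
\emph{Case 3: $0\le\eta<\pi/2$.} Follow the line $\Re(pw)=\cos\eta$, that is, $r=\cos\eta/\cos(\eta+s)$, starting on the real axis at $s=-\alpha$. Its tangent $\nu=i/p$ gives $\Re(\nu^2\Phi''(w_0))=-(\rho-1)\cos\eta<0$. On this line put
\[
K(s)=r^\rho\cos(\eta+\rho s),\qquad\text{so that}\qquad K'(s)=-\frac{\rho\,r^\rho\sin((\rho-1)s)}{\cos(\eta+s)} .
\]
For $-\alpha\le s<0$, property (ii) follows once we know that $|K(s)|<K(0)=\cos\eta$. It is enough to check this at the critical points of $K$ and at $s=-\alpha$. At a critical point, $|K|=r^{\rho-1}\cos\eta$ and $r<1$. For the endpoint, note that $\eta\le\rho\alpha$ by \eqref{alpha}, so $\tau\le(1-1/\rho)\eta$. Strict concavity of $\log\cos$ gives $\cos^\rho\tau>\cos^{\rho-1}\eta$, and hence $|K(-\alpha)|\le(\cos\eta/\cos\tau)^\rho<\cos\eta$.

Now choose $s_1>0$ with $\eta+s_1<\pi/2<\eta+\rho s_1\le\pi$. The function $K$ decreases on $[0,s_1]$. At $s=s_1$ leave the line and continue radially to $\infty$. Both terms of \eqref{rephi} decrease along this ray.
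\end{proof}

\begin{proposition}\label{near}
Let $c>0$ and $\Sigma=\{w:|\arg w-\theta|\le5\pi/(4\rho)\}$. Let $u$ be an entire function with the following properties as $|w|\to\infty$.
\begin{enumerate}
\item[(a)] In $\Sigma$, both $u$ and $u^*$ have holomorphic logarithms of the form $-c(e^{-i\theta}w)^\rho+o(|w|^\rho)$.
\item[(b)] In $\Sigma$, the function $\log|u^*/u|$ is bounded.
\item[(c)] $\log|u(re^{\pm i\varphi})|\le cr^\rho|\cos\rho(\varphi-\theta)|+o(r^\rho)$, uniformly for $0\le\varphi\le\pi$.
\end{enumerate}
Then $f(z)=\int_{\gamma_\theta}u(w)e^{zw}dw$ is nearly real.
\end{proposition}

\begin{proof}
Rescale $w$ so that $c=1/\rho$. Then $\log|u(w)|$ and $\log|u(\bar w)|$ are at most $U(w)+o(|w|^\rho)$ on $\overline H$. By (a), $f$ is entire of order at most $\rho/(\rho-1)$.

Let $\delta>0$, and let $p_n\to\infty$ with $\Im p_n\ge\delta$. Pass to a subsequence along which $p_n/|p_n|\to p=e^{i\tau}$, and take $\Gamma$ from Lemma~\ref{path}. Put $R_n=|p_n|^{1/(\rho-1)}$ and $L_n=R_n^\rho$. On a small disc about $w_0$,
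\[
\Phi_n(w)=L_n^{-1}\bigl(\log u(R_nw)-p_nR_nw\bigr)\longrightarrow\Phi(w)
\]
uniformly, so $\Phi_n$ has a critical point $w_n\to w_0$. Let
\[
E_n=L_n^{-1/2}\bigl|e^{L_n\Phi_n(w_n)}\bigr|=\exp\bigl(L_n(M(w_0)+o(1))\bigr).
\]

Suppose first that $w_0$ is not real. Translate a short fixed arc of $\Gamma$ around $w_0$ by $w_n-w_0$, and call the result $J_n$. Reconnect it to the rest of $\Gamma$ by two segments, obtaining a path $\Gamma_n$. By (a) and Cauchy's theorem, $f(-p_n)/R_n$ is the integral of $u(R_nw)e^{-p_nR_nw}$ over $\Gamma_n$ minus the integral over its mirror image in the real axis. We estimate three parts.

On $J_n$ we have $\Re\Phi_n(w)\le\Re\Phi_n(w_n)-c_1|w-w_n|^2$ for some $c_1>0$, by Lemma~\ref{path}(iii). Laplace's method shows that the integral over $J_n$ has modulus $(\sqrt{2\pi/(\rho-1)}+o(1))E_n$, and that the integral of the absolute value is $O(E_n)$.

For the mirror image of $J_n$ we use (b) and
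\begin{equation}\label{mirror}
|e^{-p_nR_n\bar w}|\le e^{-2\delta R_n\Im w}\,|e^{-p_nR_nw}|\qquad(w\in\overline H).
\end{equation}
Since $\Im w$ is bounded away from zero on $J_n$, this part is $o(E_n)$.

At all other points $w$ of $\Gamma_n$, and by \eqref{mirror} at their mirror images, the integrand is at most $\exp\bigl(L_nM(w)+o(L_n)(1+|w|^\rho)\bigr)$ in modulus. By Lemma~\ref{path}(i) and (ii), these points contribute $O(e^{L_n(M(w_0)-c_2)})=o(E_n)$, for some $c_2>0$.

If $w_0$ is real, then $\Gamma$ and its mirror image form a single path with $w_0$ as an interior point. We modify that path around $w_0$ in the same way. The first and third estimates are unchanged, and the second part is absent.

In either case $|f(-p_n)|$ is asymptotic to a positive multiple of $R_nE_n$. Replacing $u$ by $u^*$ replaces $f$ by $-f^*$, so (b) and the same contour give $f^*(-p_n)=O(R_nE_n)$. As the original sequence was arbitrary, $f$ has finitely many zeros in $\Im z\le-\delta$, and $f^*/f$ is bounded there for large $|z|$. The hypotheses are symmetric in $u$ and $u^*$, so the same holds with $f$ and $f^*$ exchanged. Finally, for $\tau=\pi-\theta$ we have $M(w_0)=1-1/\rho>0$. Thus the order of $f$ is exactly $\rho/(\rho-1)\in(1,2)$.
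\end{proof}

\section{Potentials with real spectrum}\label{sec-spec}

In this section Theorem~\ref{spec} and Corollary~\ref{line} are proved. Let $P(w)=aw^m+\cdots$ be a real polynomial of degree $m\ge3$, and put $\rho=(m+2)/2$. Consecutive Stokes directions differ by $\pi/\rho$. We use the following classical description of the solutions at infinity.

\begin{theorem}[{\cite[Chapter 2]{Si}}]\label{sib}
For each Stokes direction $\varphi$, the equation $-y''+Py=\lambda y$ has a solution $y_\varphi(w,\lambda)$, entire in $(w,\lambda)$, such that for each $\lambda$
\[
y_\varphi(w,\lambda)=(1+o(1))\,w^\kappa e^{-S(w)}\qquad(w\to\infty),
\]
uniformly in closed subsectors of $|\arg w-\varphi|<3\pi/(2\rho)$. Here $S$ is a polynomial in $w^{1/2}$ with leading term $\rho^{-1}|a|^{1/2}(e^{-i\varphi}w)^\rho$, and neither $S$ nor $\kappa$ depends on $\lambda$.
\end{theorem}

\noindent
In particular, $y_\varphi$ grows in the directions $\varphi\pm\pi/\rho$. Hence the solutions belonging to consecutive Stokes directions are independent, and every solution which decays in the direction $\varphi$ is a multiple of $y_\varphi$.

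\begin{lemma}\label{ode}
If $y$ is an eigenfunction of \eqref{evp} with eigenvalue $\lambda\in\CC$, then the function $f$ in \eqref{fy} is nearly real, and
\begin{equation}\label{feq}
4zP(D)f+2P'(D)f=(z^3+4\lambda z)f .
\end{equation}
\end{lemma}

\begin{proof}
Since $y$ decays in both of the Stokes directions $\pm\theta$, they are not consecutive. Thus $\pi/\rho\le\theta\le\pi-\pi/\rho$. The functions $y$ and $y^*$ are non-zero multiples of $y_\theta(\cdot,\lambda)$ and $y_\theta(\cdot,\bar\lambda)$. By Theorem~\ref{sib}, $u=y^2$ satisfies (a) and (b) of Proposition~\ref{near} with $c=2|a|^{1/2}/\rho$. Between two consecutive Stokes directions, $y$ is a linear combination of two solutions whose asymptotic formulas are valid there. This gives (c), so $f$ is nearly real.

The square of a solution satisfies the classical third order equation
\[
u'''=4(P-\lambda)u'+2P'u=4\bigl((P-\lambda)u\bigr)'-2P'u .
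\]
Multiply by $e^{zw}$ and integrate by parts along $\gamma_\theta$. The boundary terms vanish by Theorem~\ref{sib} and Cauchy's estimates, and \eqref{feq} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
The symbol of \eqref{feq} is $\sigma=4zP(w)+2P'(w)-z^3-4\lambda z$, and the coefficient of $w^m$ is $4az$. If $r_1,\dots,r_{m-1}\in\RR$ are the zeros of $P'$, then
\[
\frac{\partial\sigma}{\partial w}=2P'(w)\Bigl(2z+\sum_{j=1}^{m-1}\frac1{w-r_j}\Bigr).
\]
When $\Im z\cdot\Im w<0$, the imaginary parts of all terms in the bracket have the same sign. So \eqref{symb} holds, whatever the value of $\lambda$. By Lemma~\ref{ode} and Proposition~\ref{top}, we may normalize $y$ so that $f\in\LP$. Then $f$ and the left side of \eqref{feq} are real on $\RR$, and therefore $\lambda$ is real.

It remains to show that $f(0)\ne0$. Suppose that $f=zh$ with $h\in\LP$, and put $A=P'(D)h$ and $B=P''(D)h$. From \eqref{feq} and the identity $g(D)(zh)=zg(D)h+g'(D)h$ we obtain
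\begin{equation}\label{AB}
B+3zA=O(z^2)\qquad(z\to0).
\end{equation}
For $\Im\zeta<0$, the function $(z-\zeta)A+B=P'(D)\bigl((z-\zeta)h\bigr)$ lies in $\cC_0$ by \eqref{HP}. It is not identically zero, because $h$ has order greater than one. Hence $z+B/A$ takes no value with negative imaginary part on $H$. If $A(0)\ne0$, then \eqref{AB} gives $z+B/A=-2z+O(z^2)$, which is impossible. So $A(0)=0$, and $P'(D)f=zA+B$ has a multiple zero at the origin.

If $\phi\in\LP$ has order greater than one and $r\in\RR$, then $(D-r)\phi$ has the same two properties. Moreover, $(\phi'/\phi)'<0$ on $\RR$ away from the zeros of $\phi$, by \eqref{lp}. A multiple zero of $(D-r)\phi$ is therefore a zero of $\phi$, with multiplicity larger by one. Applying this $m-1$ times shows that $f$ vanishes at the origin to some order $k\ge m+1$. The coefficient of $z^{k-m+1}$ on the left of \eqref{feq} is then a non-zero multiple of $4(k-m+1)+2m$, while the right side is $O(z^{k+1})$. This contradiction completes the proof.
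\end{proof}

\begin{proof}[Proof of Corollary \ref{line}]
Let $-\psi''+V\psi=E\psi$, and put $P(w)=-V(-iw)$ and $y(w)=\psi(-iw)$. Then $P=aw^m+\cdots$ is real, its critical points are real, and $-y''+Py=-Ey$. The number $ai^{m+2}$ is the leading coefficient of $V$, which is positive or purely imaginary. Hence there is a Stokes direction $\theta$ with $|\theta-\pi/2|<\pi/(2\rho)$. By Theorem~\ref{sib}, a solution which is square integrable on the imaginary axis is a multiple of both $y_\theta$ and $y_{-\theta}$, and $\gamma_\theta$ may be rotated onto that axis in \eqref{fy}. Now apply Theorem~\ref{spec}.
\end{proof}

\section{Exponential kernels whose transforms have only real zeros}\label{sec-fourier}

We first treat polynomial exponents (Proposition~\ref{poly}). Polynomials which approximate a transcendental $G$ need not give convergent integrals along the imaginary axis. For this reason all symmetric contours are needed in the proof of Theorem~\ref{fourier}, and a suitable one is selected in Lemma~\ref{descent}.

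\begin{proposition}\label{poly}
Let $G$ be a real polynomial of degree at least three such that $G''$ has only real zeros, and let $\theta\in(0,\pi)$ be a descent direction of $G$. Then $F(z)=\frac1i\int_{\gamma_\theta}e^{G(w)+zw}dw$ is a non-zero function in $\LP$.
\end{proposition}

\begin{proof}
The function $F$ is real, and it is nearly real by Proposition~\ref{near} with $u=e^G$ and $\rho=\deg G$. Integrating the $w$-derivative of $e^{G(w)+zw}$ gives $G'(D)F+zF=0$. Here $\partial\sigma/\partial w=G''(w)$, so Proposition~\ref{top} applies.
\end{proof}

The next lemma is a length--area estimate of the kind used for Gross's star theorem; compare \cite{LRW}. What matters is that its constants do not depend on the polynomial.

\begin{lemma}\label{descent}
Let $Q$ be a polynomial, and suppose that $|w_2-w_1|\le1$ and $|Q(w_2)-Q(w_1)|\ge1$. There is a path $\Gamma$ from $w_1$ to $\infty$, with a limiting direction in which the leading term of $Q$ has negative real part, such that
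\[
\int_\Gamma|w|^k\,|e^{Q(w)}|\,|dw|\le C_k(4+|w_1|)^{8k+16}\,|e^{Q(w_1)}|\qquad(k=0,1,2,\dots),
\]
where $C_k$ depends only on $k$.
\end{lemma}

\begin{proof}
We may assume that $Q(w_1)=0$. After shortening the segment $I=[w_1,w_2]$, we may also assume that $|Q|\le1$ on $I$ and $|Q(w_2)|=1$. For one of the two points $\zeta=4e^{\pm i\pi/4}$, the component of $Q(w_2)$ orthogonal to $\zeta$ has length at least $1/\sqrt2$. For this $\zeta$, the angles $\varphi$ such that the ray $\zeta+re^{i\varphi}$, $r>0$, meets $Q(I)$ fill an interval of length at least $1/8$. All of them satisfy $\cos\varphi\le-1/2$.

Let $\omega(w)=(e+|w|)^{-1}\log^{-3/4}(e+|w|)$, and let $A<\infty$ be the area integral of $\omega^2$ over $\CC$. A change of variables gives
\[
A=\int_0^{2\pi}\!\!\int_0^\infty\sum_{Q(w)=\zeta+re^{i\varphi}}\frac{\omega(w)^2}{|Q'(w)|^2}\;r\,dr\,d\varphi .
\]
Hence one of our rays contains no critical value of $Q$ and has inner integral at most $9A$. Lift it to a curve $w(r)$, $r\ge r_0$, with $w(r_0)\in I$. Then $r_0\ge3$, and
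\begin{equation}\label{la}
\int_{r_0}^\infty\omega(w(r))^2|w'(r)|^2\,r\,dr\le9A,\qquad\Re Q(w(r))\le3-r/2 .
\end{equation}
Let $\Gamma$ be the segment $[w_1,w(r_0)]$ followed by this curve. By the Cauchy--Schwarz inequality,
\[
\log^{1/4}(e+|w(r)|)\le\log^{1/4}(4+|w_1|)+\sqrt{A\log r},
\]
so $e+|w(r)|\le(4+|w_1|)^8\exp(8A^2\log^2r)$. Since $1/\omega(w)\le(e+|w|)^2$, a second application of the Cauchy--Schwarz inequality with \eqref{la} gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fourier}]
The kernel satisfies $e^{G(-it)}=\overline{e^{G(it)}}$. By the standard properties of Laplace integrals, \eqref{F} therefore converges locally uniformly in a strip around $\RR$, the function $F$ is not identically zero, and
\begin{equation}\label{mom}
F^{(k)}(0)=\lim_{R\to\infty}\frac1i\int_{-iR}^{iR}w^ke^{G(w)}\,dw .
\end{equation}
If $G$ is quadratic, then $F$ is a Gaussian. Otherwise we claim that for all large $R$ there are points $w_1,w_2$ in the disc $|w-iR|\le1$ such that
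\begin{equation}\label{pts}
|w_2-w_1|\le1,\qquad|G(w_2)-G(w_1)|\ge3,\qquad\Re G(w_1)\le-R,
\end{equation}
and such that $\int_{[iR,w_1]}|w^ke^{G(w)}dw|\to0$ for each $k$. For a polynomial $G$ take $w_1=iR$ and $w_2=i(R+1)$, noting that $\Re G(it)$ is an even polynomial in $t$.

Let $G$ be transcendental, and put $g=G''$. If $g$ were a polynomial times $e^{bw}$, then $\Re G(it)$ would be a constant plus $\Re(e^{ibt}q(it))$ for a polynomial $q$, and would not tend to $-\infty$. So in \eqref{lp} either $c>0$ or the product is infinite, and $|g(iR)|$ grows faster than every power of $R$. Formula \eqref{lp} also gives $g'/g=O(R)$ on $|w-iR|\le1$. Hence $g(w)/g(iR)\to1$ uniformly on $|w-iR|\le R^{-2}$. Choose $\nu$ with $|\nu|=1$, $\nu^2g(iR)<0$ and $\Re(\nu G'(iR))\le0$. For large $R$, Taylor's formula gives
\[
\Re G(iR+s\nu)\le\Re G(iR)-\tfrac14|g(iR)|s^2\qquad(0\le s\le R^{-2}).
\]
The claim follows with $w_1=iR+R^{-2}\nu$ and $w_2=iR$.

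Since $G''\in\LP$, there is a real polynomial $Q$ of degree at least three such that $Q''$ has only real zeros and
\[
|Q-G|\le1,\qquad|e^Q-e^G|\le e^{-R}\qquad\text{on }|w|\le R+1 .
\]
By \eqref{pts}, Lemma~\ref{descent} provides a path $\Gamma$ from $w_1$. Let $F_R(z)$ be the integral of $\frac1ie^{Q(w)+zw}$ over the contour formed by $[0,iR]$, $[iR,w_1]$, $\Gamma$ and their reversed mirror images. By Cauchy's theorem, $F_R$ is either zero or, up to sign, one of the functions in Proposition~\ref{poly}. Thus $F_R\in\LP$. From \eqref{mom}, the claim and Lemma~\ref{descent} we get $F_R^{(k)}(0)\to F^{(k)}(0)$ for every $k$.

By the theorem of P\'olya and Schur \cite{PS}, a real power series $\sum a_kz^k/k!$ represents a function in $\LP$ if and only if each polynomial $\sum_{k=0}^n\binom nka_kx^k$ has only real zeros or vanishes identically. This condition passes to coefficientwise limits, and so $F\in\LP$.
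\end{proof}

\section{Necessity of the conditions}\label{sec-converse}

We now prove Theorem~\ref{class} and Corollary~\ref{sharp}. In each case, reality of the zeros makes certain logarithmic derivatives map $H$ into a half-plane. If they converge on a set with a limit point in $H$, then by the theorems of Montel and Vitali the limit continues holomorphically to all of $H$. For large coupling constants this limit can be expressed through the inverse of $P$.

For large $R$, the roots of $P(w)=iR$ may be numbered so that the $j$th root has $|\arg w|$ close to $(2j-1)\pi/(2m)$, for $1\le j\le m$. Let $\psi_1,\dots,\psi_m$ be the corresponding branches of $P^{-1}$ near $iR$.

\begin{lemma}\label{branches}
If each $\psi_j$ continues holomorphically to $H$, then all critical values of $P$ are real.
\end{lemma}

\begin{proof}
The identities $P(w)-p=a\prod_j(w-\psi_j(p))$ and $P'(\psi_j(p))\psi_j'(p)=1$ hold for all $p\in H$. So no critical value lies in $H$, and by symmetry none lies in the lower half-plane.
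\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Statement (i) implies (ii) and (iii) by Theorem~\ref{spec} and Proposition~\ref{poly}. If (iv) holds, then $P$ takes the same value at a critical point and at its conjugate. This gives the last assertion, once the two remaining implications are proved.

\smallskip
(iii)$\Rightarrow$(iv). Fix $1\le j\le m$, and choose $\epsilon=\pm1$ so that $\theta=j\pi/(m+1)$ is a descent direction of $\epsilon G$. The real functions $F_n(z)=\frac1i\int_{\gamma_\theta}e^{n\epsilon G(w)+zw}dw$ have order less than two and only real zeros. Hence $\chi_n(p)=(F_n'/F_n)(-np)$ maps $H$ into $\overline H$.

Let $|p|$ be large and $\arg p$ close to $\pi-\theta$. After rescaling, $\epsilon G(w)-pw$ is a small perturbation of the function $\Phi$ of Section~\ref{sec-saddle} with $\rho=m+1$ and $\eta=\pi$. Along $\gamma_\theta$, the real part of that function has a single, non-degenerate global maximum, at its critical point $e^{i\theta}$. Laplace's method gives $\chi_n(p)\to\chi(p)$ as $n\to\infty$, where $\chi(p)$ is the root of $\epsilon P(w)=p$ with argument near $\theta$. Thus $\chi$ continues holomorphically to $H$. By \eqref{alpha} with $\tau=\pi/2$, we have $\arg\chi(iR)\to(2j-1)\pi/(2m)$. So $\psi_j(p)$ equals $\chi(p)$ if $\epsilon=1$, and $\overline{\chi(-\bar p)}$ if $\epsilon=-1$. Lemma~\ref{branches} applies.

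\smallskip
(ii)$\Rightarrow$(iv). Fix $1\le j\le m-1$, and choose $\epsilon=\pm1$ so that $\theta=(j+1)\pi/(m+2)$ is a Stokes direction of $W=\epsilon P$. Let $y_{\pm\theta}$ be the solutions of $y''=n^2(W-\lambda)y$ given by Theorem~\ref{sib}, and let $\Delta_n(\lambda)$ be their Wronskian. By (ii), the entire function $\Delta_n$ has only real zeros.

We use the Liouville--Green approximation \cite[Chapter 6, Theorem 11.1]{O}. Suppose that $\Re\int\!\sqrt q\,dw$ increases along a ray to $\infty$, and that $v=\int|q^{-1/4}(q^{-1/4})''\,dw|$ is finite. Then $y''=n^2qy$ has a solution $q^{-1/4}\exp(-n\int\!\sqrt q\,dw)(1+\varepsilon)$, where $|\varepsilon|$ and $|\varepsilon'/(n\sqrt q)|$ are at most $e^{v/n}-1$, and $\varepsilon\to0$ at $\infty$.

For fixed $n$ and large $|\lambda|$, this bounds $y_{\pm\theta}$ and their derivatives by $\exp(O(|\lambda|^{1/2+1/m}))$ at $w=C|\lambda|^{1/m}e^{\pm i\theta}$, where $C$ is a large constant. Gronwall's inequality gives a bound of the same form at $w=0$. Thus $\Delta_n$ has order less than one. So $\Delta_n'/\Delta_n=\sum_k(\lambda-\lambda_k)^{-1}$, summed over the zeros, maps $H$ into the closed lower half-plane.

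Let $\Omega=\{|\lambda|>R_0,\ |\arg\lambda|<\delta_0\}$, with $R_0$ large and $\delta_0$ small. We have
\[
\lambda-W(re^{\pm i\theta})=\lambda+|a|r^me^{\pm i(\pi-2\theta)}+O(1+r^{m-1}).
\]
Hence for $\lambda\in\Omega$ the principal root $\sqrt{\lambda-W}$ is defined on $\gamma_\theta$, and $\Re(-i\sqrt{\lambda-W}\,dw)>0$ along $\gamma_\theta$. The approximation therefore applies on both rays, and $y_{\pm\theta}$ is a multiple of
\[
(\lambda-W(w))^{-1/4}\exp\Bigl(\pm in\int_0^w\sqrt{\lambda-W}\,dw\Bigr)\bigl(1+O(1/n)\bigr).
\]
The asymptotic formulas of Theorem~\ref{sib} do not involve $\lambda$, and this determines how the multiples depend on $\lambda$. Evaluating the Wronskian at $w=0$, we find for fixed $\lambda_0\in\Omega$ that
\[
\frac{\Delta_n(\lambda)}{\Delta_n(\lambda_0)}=\bigl(1+O(1/n)\bigr)\exp\Bigl(-in\int_{\gamma_\theta}\bigl(\sqrt{\lambda-W}-\sqrt{\lambda_0-W}\bigr)dw\Bigr),
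\]
locally uniformly in $\Omega$. Consequently
\[
\frac{\Delta_n'(\lambda)}{n\Delta_n(\lambda)}\longrightarrow\Pi(\lambda):=\frac1{2i}\int_{\gamma_\theta}\frac{dw}{\sqrt{\lambda-W(w)}},
\]
and $\Pi$ continues holomorphically to $H\cup\Omega$.

For large real $\lambda$, the integrand is holomorphic off the $m$ curves on which $W(w)\in[\lambda,\infty)$. Exactly $j$ of them lie to the right of $\gamma_\theta$. Their directions are $(j-1-2k)\pi/m$, for $0\le k<j$. Let $s(p)$ be the sum of the $j$ roots of $W(w)=p$ on these curves. Since $m\ge3$, we may collapse the contour onto them, which gives
\[
\Pi(\lambda)=\int_0^\infty s'(\lambda+x)\,\frac{dx}{\sqrt x} .
\]
In $\Omega$ we have $s'(p)=O(|p|^{1/m-1})$, $s''(p)=O(|p|^{1/m-2})$ and $\Pi'(p)=O(|p|^{1/m-3/2})$. Fubini's theorem yields Abel's inversion formula
\[
s'(p)=-\frac1\pi\int_0^\infty\Pi'(p+x)\,\frac{dx}{\sqrt x}.
\]
The right side is holomorphic in $H\cup\Omega$. So $s$ continues holomorphically to $H$, and by reflection to the lower half-plane.

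As $p$ moves along a quarter circle from $R$ to $\epsilon iR$, the $j$ roots become the roots of $P(w)=iR$ with $|\arg w|<j\pi/m$. Thus $\psi_1(p)+\dots+\psi_j(p)=s(\epsilon p)$ continues holomorphically to $H$ for each $j<m$. The sum of all $m$ branches is constant. Taking differences, we see that Lemma~\ref{branches} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
Define $G$ by $G(it)=-V(t)$. In the two cases
\[
G''(w)=30w^4-12aw^2+2b\qquad\text{and}\qquad G''(w)=\cos w+c .
\]
These functions are in $\LP$ when $0\le5b\le3a^2$ and $|c|\le1$, respectively, and then Theorem~\ref{fourier} applies. Smaller values of $b$ and $c$ are covered by P\'olya's theorem \cite{P27} that multiplying such a kernel by $e^{\kappa t^2}$, $\kappa>0$, keeps the zeros of its transform real.

Now let $5b>3a^2$ or $c>1$, so that $G''$ and $V''$ have positive lower bounds on $\RR$. Suppose that the transforms $F_n$ of $e^{-nV}$ have only real zeros. For $s>0$, Laplace's method gives $(F_n'/F_n)(-ins)\to it$, where $V'(t)=s$. As above, the limit continues to a holomorphic function $\chi$ on $H$, with $\chi(is)=it$ and $G'(\chi(p))=p$. Near $0$ it agrees with the inverse of $G':\RR\to\RR$, which is analytic along all of $\RR$. By reflection, $\chi$ is an injective entire function, and hence affine. This is impossible, since $G'$ is not affine.
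\end{proof}

\section{Closing remarks}

Theorem~\ref{fourier} does not apply to the Riemann $\xi$-function, whose kernel is not entire. We end with three problems which are left open by the results above.

\begin{enumerate}\itemsep 2pt
\item Decide whether (i), (ii) and (iii) of Theorem~\ref{class} remain equivalent when two critical points share a critical value.
\item Characterize the polynomials for which one fixed contour gives real eigenvalues, or real zeros, for all $\beta>0$. Real critical points are not necessary in this case, as the double well $x^4-x^2$ shows.
\item Extend Corollary~\ref{line} to transcendental potentials, as follows.
\begin{conjecture}
Let $P$ be a real entire function with $P'\in\LP$, and let $V(x)=P(ix)$. If $\Re V(x)\to+\infty$ as $x\to\pm\infty$, then all eigenvalues of $-d^2/dx^2+V$ in $L^2(\RR)$ are real.
\end{conjecture}
\end{enumerate}

\end{document}
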